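\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\def\F{\mathcal F}\def\G{\mathcal G}\def\e{\varepsilon}
\def\HH{\mathbb H}\def\rr{\mathbb R}\def\zz{\mathbb Z}
\def\ho{H\"older }\def\hh{\mathfrak h}
\def\umu{\underline\mu}\def\uom{\underline\omega}
\def\ap{\alpha_{\rm pin}}\def\dist{\operatorname{dist}}

\title{The optimal \ho exponent of perturbed skew products, and what is
lost without the product structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ilyashenko and Negut, and then Pugh, Shub and Wilkinson, gave lower bounds
for the \ho exponent with which the central fibers of a perturbed skew
product depend on the base point. We find the exact exponent. To every
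infinite compact hyperbolic set we assign a number $\alpha$, computed from
the unperturbed base map. An exponent $\theta$ is valid for all small
perturbations of all dominated skew products over this set if and only if
$\theta<\alpha$. The number $\alpha$ is at least as large as the earlier
bounds, and may be strictly larger. We then show that the theory does not
extend to arbitrary normally hyperbolic foliations. Leaf conjugacies and
center holonomies need not be \ho continuous, a normally hyperbolic
foliation need not be plaque expansive, and dynamical coherence is not an
open property.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Skew products and the \ho exponent}

This paper concerns the central fibers of a perturbed skew product over a
hyperbolic set. When the base dominates the fiber, these fibers survive a
$C^1$-small perturbation \cite{HPS}. Their \ho dependence on the base point
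was established by Ni\c tic\u a and T\"or\"ok \cite{NT} in a special case,
and by Gorodetski \cite{G}. Ilyashenko and Negut \cite{IN} obtained an
explicit exponent, assuming trivial stable and unstable bundles, local
product structure and a strong form of domination. The best result known to
us is Theorem~B of Pugh, Shub and Wilkinson \cite{PSW}. It covers
dynamically coherent laminations with compact leaves of bounded volume,
replaces uniform rates by pointwise pinching, and gives \ho continuity in
both directions.

These results bound the exponent from below. We determine it exactly, over
any hyperbolic set and with normal hyperbolicity as the only assumption.

One would like to go further and drop the product structure altogether, so
that every normally hyperbolic foliation persists and does so in a \ho way.
Persistence would follow from plaque expansivity, and the question whether
this always holds goes back to \cite{HPS}. The \ho question was left open in
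\cite{PSW}. We answer both in the negative.

All results are stated in this section: the Main Theorem in
Subsection~\ref{sub:main}, the values of the exponent in
Subsection~\ref{sub:values}, and the counterexamples in
Subsection~\ref{sub:beyond}. Section~\ref{sec:gap} proves the \ho estimate
and Section~\ref{sec:sharp} proves that it is optimal.
Section~\ref{sec:fol} gives a way to construct center foliations, which is
used for the examples in Sections~\ref{sec:twist} and~\ref{sec:pa}. Three
technical estimates are left to the Appendix.

\subsection{The optimal exponent for skew products}\label{sub:main}

Let $B$ be a Riemannian manifold and $h$ a $C^1$ diffeomorphism of an open
subset of $B$ onto its image. Let $\Lambda$ be an infinite compact invariant
hyperbolic set, $T_\Lambda B=E^s\oplus E^u$, with both bundles nonzero. We
use an adapted metric: $\|dh|E^s\|\le\lambda$ and
$\|dh^{-1}|E^u\|\le\lambda$ for some $\lambda<1$. Write $b_k=h^k(b)$ and
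$$
\mu_N^+(b)=\|(dh^N|E^u_b)^{-1}\|,\qquad \umu_N^+(b)=\|dh^N|E^u_b\|^{-1}.
$$
Define $\mu_N^-$, $\umu_N^-$ in the same way from $h^{-1}$ and $E^s$. Then
$\umu_N^\pm\le\mu_N^\pm\le\lambda^N$.

Let $M$ be a closed manifold and $\F(b,m)=(h(b),f_b(m))$ a $C^1$ skew
product whose fiber maps are diffeomorphisms of $M$. Write
$\F^n(b,m)=(b_n,f_b^n(m))$ for $n\in\zz$.

\begin{Def}
The skew product is \emph{dominated} if for some $N\ge1$
\begin{equation}\label{eq:dom}
\|df_b^{\pm N}(m)\|\cdot\mu_N^\pm(b)<1\qquad\text{for all }(b,m)\in\Lambda\times M.
\end{equation}
A \emph{$\rho$-perturbation} of $\F$ is a $C^1$ diffeomorphism $\G$ such that
$\G^{\pm1}$ is $\rho$-close to $\F^{\pm1}$ in $C^1$ on a fixed neighborhood
of $\Lambda\times M$.
\end{Def}

The modified dominated splitting condition of \cite{IN} implies
\eqref{eq:dom} with $N=1$.

Fix a small $\delta>0$, depending only on $h$. For distinct
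$b,b'\in\Lambda$ with $d(b,b')\le\delta$, let $n^\pm$ be the first $n\ge0$
such that $d(b_{\pm n},b'_{\pm n})>\delta$. At least one of these two
\emph{separation times} is finite. Put
\begin{equation}\label{eq:omega}
\omega_N^\pm(b,b')=\prod_{0\le j<n^\pm/N}\mu_N^\pm(b_{\pm jN}),\qquad
\omega_N=\max(\omega_N^+,\omega_N^-).
\end{equation}
An infinite product here equals $0$. Roughly, $\omega_N$ is the largest
distance at which two orbits with these separation times could start.

\begin{Def}
The \emph{separation exponent} of $(h,\Lambda)$ is
$$
\alpha=\sup_{N\ge1}\alpha_N,\qquad
\alpha_N=\liminf_{d(b,b')\to0}\frac{\ln\omega_N(b,b')}{\ln d(b,b')}.
$$
\end{Def}

\begin{Thm}[The Main Theorem]\label{thm:main}
Let $\F$ be a dominated skew product over $(h,\Lambda)$.

a) For small $\rho$, every $\rho$-perturbation $\G$ has an invariant set
$Y=\bigsqcup_{b\in\Lambda}W_b$. Here $W_b$ is the graph of a $C^1$ map
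$\beta_b:M\to B$, and
\begin{equation}\label{eq:small}
\G(W_b)=W_{h(b)},\qquad d_{C^1}(\beta_b,b)=O(\rho).
\end{equation}
The map $H:Y\to\Lambda\times M$, $H(\beta_b(m),m)=(b,m)$, is a
homeomorphism.

b) For every $0<\theta<\alpha$ there are $\rho,C>0$ such that all
$\rho$-perturbations satisfy
\begin{equation}\label{eq:hol}
d_{C^0}(\beta_b,\beta_{b'})\le C\,d(b,b')^\theta\qquad\text{for all }b,b'\in\Lambda.
\end{equation}

c) The range $\theta<\alpha$ cannot be enlarged, whatever $(h,\Lambda)$ is.
The product $h\times{\rm id}_{S^1}$ has arbitrarily small perturbations for
which \eqref{eq:hol} with $\theta=\alpha$ fails for every $C$.
\end{Thm}

By b), the map $H^{-1}$ is $\theta$-H\"older. So $H\G H^{-1}$ is a skew
product over $h$ whose fiber maps are $\theta$-\ho in $b$ in the $C^0$
metric.

\begin{Rem}
Statements b) and c) together show that $\alpha$ depends neither on $\delta$
nor on the metric. They identify the best exponent that can be stated in
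terms of the base, which is the form of the estimate in \cite{IN}. We do not
claim that every individual $\F$ has perturbations as in c).
\end{Rem}

\subsection{Values of the exponent}\label{sub:values}

Let $\ap$ be the supremum of those $\theta$ for which, for some $N$,
\begin{equation}\label{eq:pinch}
\mu_N^\pm(b)\le\umu_N^\pm(b)^\theta\qquad\text{for all }b\in\Lambda.
\end{equation}
The exponent $\min(\ln\lambda/\ln\lambda_-,\ln\mu/\ln\mu_-)$ of \cite{IN}
satisfies \eqref{eq:pinch} with $N=1$. The pinching condition of \cite{PSW},
applied to all iterates of the map, yields the exponents below $\ap$.

\begin{Thm}\label{thm:values}
a) One has $0<\ap\le\alpha\le1$. For $\theta<\ap$ and small $\rho$, the map
$H$ is $\theta$-\ho as well. If $h$ is $C^2$ and $\theta$ satisfies
\eqref{eq:pinch}, then $H^{\pm1}$ are \ho with exponent $\theta-O(\rho)$ and
a constant independent of $\rho$.

b) Let $h$ be a $C^2$ Anosov diffeomorphism of a closed manifold
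$B=\Lambda$. Then
$$
\alpha=\ap=\inf_{p\ \rm periodic}\ \min\left(
\frac{\chi^u_{\min}(p)}{\chi^u_{\max}(p)},\
\frac{\chi^s_{\min}(p)}{\chi^s_{\max}(p)}\right).
$$
Here $\chi^u_{\min}$, $\chi^u_{\max}$ (respectively $\chi^s_{\min}$,
$\chi^s_{\max}$) are the extreme absolute values of the positive
(respectively negative) Lyapunov exponents.

c) There are solenoidal attractors with $\alpha=1$ and $\ap$ arbitrarily
small.
\end{Thm}

Thus a linear Anosov map of a torus has $\alpha=1$ exactly when its
expanding eigenvalues all have one modulus and its contracting eigenvalues
all have one modulus.

\subsection{Beyond skew products}\label{sub:beyond}

Let $f$ be a partially hyperbolic diffeomorphism of a closed manifold, with
splitting $E^s\oplus E^c\oplus E^u$. It is \emph{dynamically coherent} if
$E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant
foliations with $C^1$ leaves. Their intersection is the \emph{center
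foliation}, and $f$ is normally hyperbolic at it.

A pseudo-orbit $(x_n)_{n\in\zz}$ \emph{respects plaques} if $f(x_n)$ and
$x_{n+1}$ always lie in a common small center plaque. The foliation is
\emph{plaque expansive} if, for some $\e>0$, any two plaque-respecting
$\e$-pseudo-orbits that stay $\e$-close lie in common plaques. In that case,
by \cite[Theorem 7.1]{HPS}, for every $g$ that is $C^1$-close to $f$ there
is a \emph{leaf conjugacy} from $f$ to $g$. This is a homeomorphism $\hh$
close to the identity which takes the center foliation of $f$ to a center
foliation of $g$, and for which $\hh^{-1}g\hh(x)$ and $f(x)$ always lie in a
common plaque. For skew products, $H^{-1}$ plays this role.

In \cite{PSW} it is asked whether the leaf conjugacy and the center
holonomies are \ho in general. They are not.

\begin{Thm}\label{thm:twist}
a) On a closed $3$-manifold there is a smooth family $f_T$, $T\in[1,2]$, of
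$C^\infty$ volume-preserving, partially hyperbolic, dynamically coherent and
plaque expansive diffeomorphisms with the following property. For every
$T<2$ and every $T'>T$ close to $T$, no leaf conjugacy from $f_T$ to
$f_{T'}$ is \ho continuous, with any exponent.

b) On a closed $4$-manifold there is a nonempty $C^1$-open set of partially
hyperbolic, dynamically coherent and plaque expansive diffeomorphisms whose
center and center-stable foliations have holonomy maps, between smooth
transversals, that are not \ho continuous.
\end{Thm}

The maps $f_T$ are a variant of the Dehn twist examples of Bonatti, Gogolev
and Potrie \cite{BGP}, who asked whether their examples are coherent and
plaque expansive. Maps of this kind are related to the geodesic flow by a
collapsing map, see \cite{BFP}. The passage from a) to b) uses the
suspension idea of \cite{PSW}.

Plaque expansivity itself may fail. The question whether it follows from
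normal hyperbolicity is recorded as open in \cite{PSW,PS}, and the question
whether coherence is an open property in \cite{AVW}.

\begin{Thm}\label{thm:pa}
On a closed $4$-manifold there is a $C^\infty$ volume-preserving, partially
hyperbolic, dynamically coherent diffeomorphism whose center foliation is
not plaque expansive. It is a $C^\infty$ limit of diffeomorphisms that are
not dynamically coherent.
\end{Thm}

The example is the time-one map of the fiberwise geodesic flow of a surface
bundle with pseudo-Anosov monodromy. Fiberwise Anosov flows are studied in
\cite{FG}. That pseudo-Anosov classes obstruct coherence in dimension three
was discovered by Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}, whose
construction also uses a path of hyperbolic metrics. Our proof of the first
assertion is direct, and the second one uses \cite{BFFP}. The center of the
example is two-dimensional; we do not settle the case of one-dimensional
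center.

\section{The gap between two central leaves}\label{sec:gap}

In this section we prove statements a) and b) of Theorem~\ref{thm:main}, and
Theorem~\ref{thm:values}. The main point is that the horizontal gap between
two leaves evolves almost by the linear cocycle $dh$, whatever happens in
the fiber.

\subsection{The leaves and the gaps}

Condition \eqref{eq:dom} says that $\F$ is normally hyperbolic at the fibers
$\{b\}\times M$, $b\in\Lambda$. We take the following from
\cite[\S6]{HPS}. For small $\rho$ there are $C^1$ maps $\beta_b$ whose graphs
satisfy $\G(W_b)=W_{h(b)}$, and $\sup_bd_{C^1}(\beta_b,b)\to0$ as
$\rho\to0$. The bound $O(\rho)$ in \eqref{eq:small} is derived in
Subsection~\ref{app:size}.

Near $b\in\Lambda$ we work in the chart $\exp_b$, with the norm
$|v|=\max(|v^s|,|v^u|)$. Let $\varpi$ be a common modulus of continuity of
the derivative of $h$ in these charts. If $h$ is $C^2$, then
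$\varpi(t)=O(t)$. Let $(y_k,m_k)$ be a piece of a $\G$-orbit with $y_k$
close to $b_k$. Its \emph{gaps} from the leaves of $b$ are
$$
\Delta_k=y_k-\beta_{b_k}(m_k)\in T_{b_k}B .
$$

\begin{Lem}\label{lem:gap}
$|\Delta_{k+1}-dh\,\Delta_k|\le\e_k|\Delta_k|$, where
$\e_k=C\rho+\varpi(|y_k|+C\rho)$.
\end{Lem}

\begin{proof}
Let $(y',m')=\G(\beta_{b_k}(m_k),m_k)$. By invariance,
$y'=\beta_{b_{k+1}}(m')$. The mean value theorem gives
$$
|y_{k+1}-y'-dh\,\Delta_k|\le\big(C\rho+\varpi(|y_k|+C\rho)\big)|\Delta_k|,
\qquad d(m',m_{k+1})\le C|\Delta_k|.
$$
Since $\beta_{b_{k+1}}$ is $O(\rho)$-Lipschitz,
$|y'-\beta_{b_{k+1}}(m_{k+1})|\le C\rho|\Delta_k|$.
\end{proof}

\begin{Lem}\label{lem:cone}
For each $N$ there are $e_N,C>0$ such that, if
$e=\e_0+\dots+\e_{N-1}\le e_N$, then
$$
|\Delta_N|\le(1+Ce)\,|\Delta_0|/\umu_N^+(b).
$$
If moreover $|\Delta_0^u|\ge|\Delta_0^s|$, then
$|\Delta_N^u|\ge|\Delta_N^s|$ and
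$$
|\Delta_N|\ge(1-Ce)\,|\Delta_0|/\mu_N^+(b)\ge\lambda^{-1/2}|\Delta_0|.
$$
The same holds in backward time, with $s$ and $u$ exchanged and with
$\mu_N^-$, $\umu_N^-$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:gap}, $\Delta_N=dh^N\Delta_0+O(e)|\Delta_0|$. The map
$dh^N$ contracts $E^s$, and it expands each vector of $E^u$ by a factor
between $1/\mu_N^+$ and $1/\umu_N^+$. This gives the forward statements. For
small $\e_k$, Lemma~\ref{lem:gap} also gives
$|\Delta_k-dh^{-1}\Delta_{k+1}|\le C\e_k|\Delta_{k+1}|$, hence the backward
ones.
\end{proof}

Fix $\delta_0$, depending only on $h$, so that Lemma~\ref{lem:cone} with
$N=1$ applies whenever $d(y_k,b_k)\le\delta_0$ and $\rho$ is small. In that
case we say that the orbit \emph{follows} $b$. We also require that local
stable and unstable manifolds of size $\delta_0$ exist. The number $\delta$
of Subsection~\ref{sub:main} is taken much smaller than $\delta_0$. Since
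gaps of an orbit that follows $b$ are bounded, we get:

\begin{Cor}\label{cor:follow}
If the forward orbit of a point follows $b$, then
$|\Delta_0^u|\le|\Delta_0^s|$. If its whole orbit follows $b$, then the
point lies in $W_b$.
\end{Cor}

Applying Lemma~\ref{lem:cone} with $N=1$ to $\G=\F$, we also get
\begin{equation}\label{eq:exp}
d(b_k,b'_k)\le C\lambda^{\min(n^+-k,\ n^-+k)/2},\qquad -n^-<k<n^+.
\end{equation}

\subsection{A two-sided estimate}

Define $\uom_N^\pm$ and $\uom_N$ by \eqref{eq:omega} with $\umu$ in place of
$\mu$.

\begin{Prop}\label{prop:two}
For all $N\ge1$ and $\e>0$ there are $\rho,C>0$ such that, for every
$\rho$-perturbation, every $m\in M$ and all $b\ne b'$ with $d(b,b')\le1/C$,
\begin{equation}\label{eq:two}
C^{-1}\,\uom_N^{\,1+\e}\le d(\beta_b(m),\beta_{b'}(m))\le C\,\omega_N^{1-\e}.
\end{equation}
If $h$ is $C^2$, one may take $\e=O(\rho)$ with $C$ independent of $\rho$,
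and $\e=0$ for $\G=\F$.
\end{Prop}

\begin{proof}
Let $\Delta_k$ be the gaps of the orbit of $(\beta_{b'}(m),m)$ from the
leaves of $b$. Then $|\Delta_0|$ is comparable to the distance in
\eqref{eq:two}, and $d(y_k,b'_k)=O(\rho)$. Given $\e'\le e_N/N$,
estimate \eqref{eq:exp} provides $L$ such that, for small $\rho$,
$$
\e_k\le\e'\qquad\text{whenever }-n^-+L\le k\le n^+-L.
$$
If $d(b,b')$ is small, then $n^\pm>L+N$.

Suppose $n^+<\infty$, and let $n$ be the largest multiple of $N$ not
exceeding $n^+-L$. Since $h$ is Lipschitz, $d(b_n,b'_n)$ is bounded below.
So, for small $\rho$, $|\Delta_n|$ is bounded above and below by positive
constants. Apply Lemma~\ref{lem:cone} to the blocks $[jN,(j+1)N]$ inside
$[0,n]$. Only boundedly many factors of \eqref{eq:omega} are left out, so
$$
|\Delta_0|\ge C^{-1}e^{-C\e'n}\,\uom_N^+,\qquad\text{and}\qquad
|\Delta_0|\le Ce^{C\e'n}\,\omega_N^+\ \text{ if }\ |\Delta_0^u|\ge|\Delta_0^s|.
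$$
If $n^+=\infty$, the first inequality is trivial and the second holds with
right side $0$. The constant in the exponents depends only on $N$, and
$\uom_N^+\le\omega_N^+\le\lambda^n$. Hence, for small $\e'$, the exponential
factors are absorbed by the powers $1\pm\e$. The same argument in backward
time gives the lower bound with $\uom_N^-$, and the upper bound with
$\omega_N^-$ when $|\Delta_0^s|\ge|\Delta_0^u|$. This proves \eqref{eq:two}.

If $h$ is $C^2$, choose $L$ for $\e'=e_N/N$. By \eqref{eq:exp},
$\sum_{0\le k<n}\e_k\le C\rho n+C$, and this sum may be used in place of
$\e'n$.
\end{proof}

\subsection{Proof of the \ho estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main} a), b) and
Theorem~\ref{thm:values} a)]
If $\theta<\alpha$, choose $N$ and $\theta<\theta'<\alpha_N$. Then
$\omega_N\le d(b,b')^{\theta'}$ for close $b,b'$. So \eqref{eq:hol} follows
from the upper bound in \eqref{eq:two}. For distant $b,b'$ it is trivial.

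For $\G=\F$, estimate \eqref{eq:two} reads
\begin{equation}\label{eq:twoF}
C^{-1}\uom_N^{\,1+\e}\le d(b,b')\le C\omega_N^{1-\e}.
\end{equation}
The upper bound gives $\alpha\le1$. Condition \eqref{eq:pinch} holds for
small $\theta>0$, and it implies $\omega_N\le\uom_N^{\,\theta}$. With the
lower bound in \eqref{eq:twoF} this gives $\alpha\ge\ap>0$. Combining
$\omega_N\le\uom_N^{\,\theta}$ with \eqref{eq:two} and \eqref{eq:twoF}, we
bound each of the two quantities $d(b,b')$ and $d(\beta_b(m),\beta_{b'}(m))$
by a constant times the other one to the power $\theta(1-\e)/(1+\e)$. For
distant $b,b'$ both are bounded below. As the $\beta_b$ are uniformly
Lipschitz, the assertions about $H^{\pm1}$ follow, including the $C^2$ case.
In particular the $W_b$ are disjoint and $H$ is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values} b), c)]
b) Let $\alpha_{\rm per}$ be the infimum in the statement. Let $p$ have
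period $q$. Take $z\ne p$ on the local invariant manifold of $p$ that
corresponds to the exponent $\chi^u_{\max}(p)$, and put $b=p$,
$b'=h^{-kq}(z)$. Then
$$
d(b,b')=e^{-kq\chi^u_{\max}+o(k)},\qquad n^+\le kq+O(1).
$$
By submultiplicativity,
$\omega_N\ge c\|(dh^{n^+}|E^u_p)^{-1}\|\ge c'e^{-kq\chi^u_{\min}}$. So
$\alpha_N\le\chi^u_{\min}/\chi^u_{\max}$ for each $N$. The stable case is
symmetric, and thus $\alpha\le\alpha_{\rm per}$.

Now let $\theta<\alpha_{\rm per}$. The Lyapunov exponents of an ergodic
hyperbolic measure of a $C^2$ diffeomorphism are limits of those of periodic
orbits \cite{WS}. Hence the subadditive sequences
$\ln\mu_N^\pm-\theta\ln\umu_N^\pm$ have growth rate at most
$(\alpha_{\rm per}-\theta)\ln\lambda<0$ for every ergodic measure. The
uniform growth rate of a continuous subadditive sequence is the supremum of
its growth rates over ergodic measures \cite{Sch}. So \eqref{eq:pinch} holds
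for large $N$, and $\alpha_{\rm per}\le\ap\le\alpha$.

c) On $S^1\times\mathbb C\times\rr$ take
$h(y,z,w)=(2y,\ e^{2\pi iy}+\kappa z,\ \kappa'w)$, where
$0<\kappa'<\kappa<0.1$. The attractor is the Smale--Williams solenoid in
$\{w=0\}$. The numbers $\mu_N^\pm$, and hence $\alpha$, are the same as for
the solenoid map on $\{w=0\}$. That map satisfies \eqref{eq:pinch} with
$\theta=1$, so $\alpha=1$. On the other hand $\ap=\ln\kappa/\ln\kappa'$.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

Here $\F=h\times{\rm id}_{S^1}$. We bend an orbit so that it approaches
another one as slowly as possible in backward time. The fiber serves as a
clock, which lets us act independently at different moments even if the base
orbit is recurrent.

\begin{Lem}\label{lem:bend}
For every open arc $I\subset S^1$ and small $\e>0$ there are an
$\e$-perturbation $\G$, equal to $\F$ outside $B\times I$, and points
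$b\ne b'$ in $\Lambda$ and $m_0\in I$, such that
$d(\beta_b(m_0),\beta_{b'}(m_0))\ge\e^{-1}d(b,b')^\alpha$.
\end{Lem}

\begin{proof}
Fix a small $\sigma>0$, and then $N$ such that
$\frac\sigma2(1+\sigma)^N\ge(1+\frac\sigma2)^N$. Since $\alpha_N\le\alpha$,
there is a sequence of pairs with $d=d(b,b')\to0$ and
$\omega_N\ge d^{\alpha+o(1)}$. We may assume $\omega_N=\omega_N^+$;
otherwise we perturb $\F^{-1}$ and invert. Then $n=n^+$ is finite, and
$n\ge c\ln(1/d)$ because $h$ is Lipschitz. Below, $o(1)$ refers to $d\to0$.

\emph{The clock.} Put $t=|I|/(3n)$. Let $\psi\ge{\rm id}$ be a
diffeomorphism supported in $I$, $o(1)$-close to the identity in $C^1$, and
equal to the translation by $t$ on the middle third of $I$. Let $m_0$ be the
left end of that third and $m_k=\psi^k(m_0)$. The sequence $m_k$ is
monotone, and $m_k=m_0+kt$ for $0\le k\le n$.

\emph{The bent orbit.} Let $b^*\in B$ be the intersection point of
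$W^u_{\rm loc}(b)$ and $W^s_{\rm loc}(b')$. Then
$d(h^kb^*,b'_k)=O(d)$ for $k\ge0$. Hence $h^kb^*\in W^u_{\rm loc}(b_k)$ for
$k\le n$, and $\delta/2\le d(h^nb^*,b_n)\le C\delta$. Choose a multiple $J$
of $N$, with $J<n$ and $J=n-O(\ln n)$, such that
$$
n^{-C}\le d(h^Jb^*,b_J)\le t/2 .
$$
Put $w_k=h^kb^*$ for $k\ge J$.

Identify $W^u_{\rm loc}(b_k)$ with a ball in $E^u_{b_k}$ by projecting in
the chart. For $k=J,J-1,\dots,1$ define $w_{k-1}=h^{-1}(\hat w_k)$, where
$$
\hat w_k=(1+\sigma)w_k\ \text{ if }N\nmid k,\qquad
\hat w_k=(1+\sigma)(w_k\pm\sigma|w_k|e)\ \text{ if }N\mid k .
$$
In the second case, $e$ is a unit vector most expanded by
$A=(dh^N|E^u_{b_{k-N}})^{-1}$. By the triangle inequality, the sign can be
chosen so that $|A(w_k\pm\sigma|w_k|e)|\ge\sigma\|A\||w_k|$.

For small $\sigma$ we have $|w_{k-1}|\le|w_k|$. So $d(w_k,b_k)\le t$ for
$0\le k\le J$, and $h^{-1}$ is linear at this scale up to a relative error
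$o(1)$. For $N\mid k$ this gives
$$
|w_{k-N}|\ge\tfrac\sigma2(1+\sigma)^N\mu_N^+(b_{k-N})\,|w_k|.
$$
Multiplying these inequalities, for small $d$ we obtain
\begin{equation}\label{eq:w0}
|w_0|\ge n^{-C}(1+\tfrac\sigma2)^n\,\omega_N^+\ge d^{\,\alpha-c\sigma}.
\end{equation}

\emph{The perturbation.} For $1\le k\le J$ consider the ball in
$B\times S^1$ with center $(w_k,m_k)$ and radius $d(w_k,b_k)/3$. These balls
are disjoint, because the $m_k$ are $t$ apart. Also
$d(\hat w_k,w_k)=O(\sigma)\,d(w_k,b_k)$. So there is a diffeomorphism
$\Theta$ supported in these balls, preserving the coordinate $m$, and
$O(\sigma)$-close to the identity in $C^1$, which takes each
$(\hat w_k,m_k)$ to $(w_k,m_k)$. Put $\G=\Theta\circ(h\times\psi)$. For
small $\sigma$ and $d$ it is an $\e$-perturbation.

The sequence $(b_k,m_k)$, $k\in\zz$, avoids the balls, so it is a
$\G$-orbit. By Corollary~\ref{cor:follow}, $\beta_b(m_0)=b$. The sequence
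$(w_k,m_k)$, $k\ge0$, is a $\G$-orbit that follows $b'$. By the same
corollary, the vector $w_0-\beta_{b'}(m_0)$ lies in the cone
$|v^u|\le|v^s|$. But $w_0-b$ makes an angle $o(1)$ with $E^u$. Hence
$d(b,\beta_{b'}(m_0))\ge c|w_0|$, and \eqref{eq:w0} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} c)]
Apply Lemma~\ref{lem:bend} to disjoint arcs $I_i$ with $\e_i=2^{-i}\rho$.
Let $\G$ coincide with the $i$-th map on $B\times I_i$ and with $\F$
elsewhere. Since $\e_i\to0$, this is a $C^1$ diffeomorphism, and it is a
$\rho$-perturbation. The strips $B\times I_i$ are invariant. By
Corollary~\ref{cor:follow}, the leaves of $\G$ in each strip are those of
the $i$-th map. So \eqref{eq:hol} with $\theta=\alpha$ would require
$C\ge\e_i^{-1}$ for all $i$.
\end{proof}

\section{Center foliations from boundary maps}\label{sec:fol}

In both of our examples the invariant foliations are level sets of maps to
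the ideal boundary of the hyperbolic plane.

\begin{Lem}\label{lem:fol}
Let $f$ be a partially hyperbolic diffeomorphism of a closed manifold with
$\dim E^s=\dim E^u=1$, and let $\tilde f$ be a lift of $f$ to a regular
cover. Let $\xi^+,\xi^-$ be continuous maps from the cover to a circle, whose
level sets are permuted by $\tilde f$ and by the deck transformations.
Suppose that, for some $r>0$, the map $\xi^+$ is injective on unstable arcs
of length at most $r$, and $\xi^-$ on stable arcs of length at most $r$.

Then the components of the level sets of $\xi^+$, $\xi^-$ and
$(\xi^-,\xi^+)$ project to invariant foliations tangent to $E^{cs}$,
$E^{cu}$ and $E^c$. Two nearby points of the cover lie in a common center
plaque if and only if both $\xi^+$ and $\xi^-$ agree at them.
\end{Lem}

\begin{proof}
In an adapted metric, narrow cones around $E^u$ are invariant, and their
vectors are expanded by factors at most some $K$. Consider curves of length
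in $[r/K,r]$ tangent to narrower and narrower cones. Modulo deck
transformations they subconverge to unstable arcs. So, if the cones are
narrow enough, $\xi^+$ separates the ends of each such curve. A shorter curve
has an iterate with length in $[r/K,r]$. Hence $\xi^+$ is injective on every
curve of length at most $r$ tangent to the cones.

Near any point take smooth coordinates $(y,t)$, $t\in\rr$, with $\partial_t$
interior to the cones. Then $\xi^+$ is strictly monotone in $t$. So
$(y,\xi^+)$ is a topological chart, and the level sets are locally graphs
$t=t(y)$. Consider all limits of directions of chords of level sets, as the
ends of the chord tend to one point. By the previous paragraph, no such limit
is interior to a cone. The set of these limits is invariant under
$d\tilde f$, so it is contained in $E^{cs}$. Since $E^{cs}$ is continuous and
transverse to $\partial_t$, the graphs are $C^1$ and tangent to $E^{cs}$.

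The same argument applies to $\xi^-$. The two foliations are transverse, and
intersecting them gives the remaining claims.
\end{proof}

\section{\ho continuity lost}\label{sec:twist}

In this section we prove Theorem~\ref{thm:twist}. We compose a geodesic flow
with a Dehn twist. An orbit that crosses the twisting curve at time $n$ has
to wind around it for a time proportional to $n$. The successive crossing
times therefore grow geometrically, and their ratio depends on the speed of
the flow.

\subsection{The twist}

Let $S=\Gamma\backslash\HH$ be a closed oriented hyperbolic surface with a
nonseparating simple closed geodesic of small length $\ell$. In this section
$o(1)$ refers to $\ell\to0$ and is uniform in all other data. The lifts of
the geodesic are called \emph{walls}, and the components of their complement
\emph{chambers}. A \emph{half-plane} is always closed and bounded by a wall.
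By the collar lemma \cite{FM}, the distance between distinct walls tends to
infinity as $\ell\to0$.

For a wall $c$ with a chosen positive side, let $r_c$ be the signed distance
to $c$. Let $A_c^t$ be the translation by $t$ along $c$, in the direction
that has the positive side on its left. Then $A_c^\ell\in\Gamma$. Fix a
smooth odd function $\chi$, equal to $0$ on $[0,10]$ and to $1$ on
$[11,\infty)$. Near each wall consider the map
$v\mapsto A_c^{\ell\chi(r_c)}v$ of $T^1\HH$, where $r_c$ is evaluated at the
footpoint of $v$. It does not depend on the choice of side. These maps
descend to $T^1S$ and extend by the identity to a volume-preserving
diffeomorphism $D$, which covers the square of a Dehn twist.

Fix a lift $\tilde D$ of $D$ to $T^1\HH$. It covers a diffeomorphism $\tau$
of $\HH$ that permutes the walls. There are $g_c,g_Q\in\Gamma$ such that
\begin{itemize}
\item $\tilde D=g_cA_c^{\ell\chi(r_c)}$ over the $100$-neighborhood of a
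wall $c$;
\item $\tilde D=g_Q$ over the part of a chamber $Q$ that is at distance more
than $11$ from all walls;
\item $g_Q=g_cA_c^{\pm\ell}$ for the two chambers adjacent to $c$.
\end{itemize}
Thus over every ball of radius $20$ the map $\tilde D$ is $O(\ell)$-close in
$C^1$ to an element of $\Gamma$, and on $Q$ the map $\tau$ is
$O(\ell)$-close to $g_Q$. In particular $\tau$ is bi-Lipschitz. It extends
to a homeomorphism $\Phi$ of $\partial\HH$, which equals $g_Q$ on the ideal
boundary of $Q$. For $\eta\in\partial\HH$ and for a wall or half-plane $P$ we
write $\eta_n=\Phi^n\eta$ and $P_n=\tau^nP$.

Let $\phi^t$ be the geodesic flow. For $v\in T^1\HH$ and
$\eta\in\partial\HH$ put $u(v,\eta)=\tan(\vartheta/2)$, where $\vartheta$ is
the signed angle from $v$ to the ray pointing at $\eta$. Then
$u(\phi^tv,\eta)=e^tu(v,\eta)$. In Subsection~\ref{app:bdry} we check that
\begin{equation}\label{eq:bdry}
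u(\tilde Dv,\Phi\eta)=u(v,\eta)+o(1)\qquad\text{if }|u(v,\eta)|\le1 .
\end{equation}

\subsection{Chains}

\begin{Def}
A \emph{chain} is a sequence $(v_n)_{n\ge0}$ in $T^1\HH$ such that
$d(v_{n+1},\phi^{T_n}\tilde Dv_n)\le\sqrt\ell$ for some $T_n\in[1,2]$. It
\emph{aims at} $\eta$ if $|u(v_n,\eta_n)|\le1$ for all $n$. We denote the
footpoint of $v_n$ by $z_n$.
\end{Def}

By \eqref{eq:bdry}, if $|u(v_n,\eta_n)|\le1$ then
$u(v_{n+1},\eta_{n+1})=e^{T_n}u(v_n,\eta_n)+o(1)$. Hence the closed arcs
$\{\eta:|u(v_n,\eta_n)|\le1\}$ are nested, and the points at which a chain
aims form a nonempty closed arc. At each of these points,
\begin{equation}\label{eq:aim}
u(v_n,\eta_n)=o(1)\quad\text{uniformly in }n.
\end{equation}

\begin{Lem}\label{lem:step}
Let a chain aim at a point $\eta$ of the ideal boundary of a half-plane $P$,
and put $r_n=\dist(z_n,P_n)$. If the shortest segment from $z_n$ to $P_n$
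meets at most one wall other than $\partial P_n$, then
$r_{n+1}\le\max(r_n,1)-1/3$.
\end{Lem}

\begin{proof}
Apply $g_Q$ to the piece of the segment in each chamber $Q$. The result
starts $O(\ell)$-close to $\tau z_n$, ends in $P_{n+1}$, and has at most one
jump, of length $2\ell$. So $\dist(\tau z_n,P_{n+1})\le r_n+O(\ell)$.

By \eqref{eq:bdry} and \eqref{eq:aim}, $z_{n+1}$ is $o(1)$-close to the point
at distance $T_n$ on the ray from $\tau z_n$ to $\eta_{n+1}$. Let $r(t)$ be
the signed distance to $\partial P_{n+1}$ along this ray, positive outside
$P_{n+1}$. Then $\sinh r(t)=ae^t+a'e^{-t}$, and $a\le0$ because the ray ends
in the ideal boundary of $P_{n+1}$. Hence $\sinh r(t)\le e^{-t}\sinh r(0)$.
For $t\ge1$ this gives $r(t)\le\max(r(0),1)-1/2$.
\end{proof}

We say that such a half-plane $P$ is \emph{reached} at time $n$ if
$r_n\le1$. The lemma then applies, so $P$ remains reached at all later times.

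Suppose that all half-planes strictly containing $P$ are reached at time $n$.
Any wall other than $\partial P_n$ that meets the segment in
Lemma~\ref{lem:step} bounds a half-plane containing $P_n$, so it is within
distance $1$ of $z_n$. There is at most one such wall. Thus:
\begin{equation}\label{eq:progress}
\begin{gathered}
\text{once all larger half-planes are reached, $r_n$ decreases}\\
\text{by at least $1/3$ at each step until $P$ is reached.}
\end{gathered}
\end{equation}

\begin{Lem}\label{lem:unique}
If a chain aims at $\eta$, then every half-plane with $\eta$ in its ideal
boundary is eventually reached. A chain aims at exactly one point.
\end{Lem}

\begin{proof}
The half-planes that contain a given $P$ and are not reached at time $0$
form a finite nested family. Applying \eqref{eq:progress} to them in turn,
starting from the largest, proves the first claim.

Suppose that a chain aims at all points of a nondegenerate arc. Since
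$\Gamma$ is cocompact, this arc contains the ideal boundary of some
half-plane $P$. By \eqref{eq:aim}, $P_n$ is seen from $z_n$ under an angle
$o(1)$ for every $n$. So $P$ is never reached, a contradiction.
\end{proof}

\subsection{The invariant foliations}

Let $K$ be a point or a circle $\rr/L\zz$. Consider a map of $K\times T^1S$,
\begin{equation}\label{eq:F0}
F_0(s,v)=(\psi(s),\phi^{T(s)}Dv),\qquad 1\le T\le2,\quad |T'|\le\ell,\quad|\psi'-1|\le\ell .
\end{equation}
Let $F$ be any diffeomorphism sufficiently $C^1$-close to $F_0$. Let
$\tilde F$ be its lift to $K\times T^1\HH$ close to
$(\psi,\phi^{T}\tilde D)$. Use the frame $\partial_s,V^0,V^u,V^s$, where the
last three fields generate the geodesic and horocycle flows. In this frame
$dF={\rm diag}(1,1,e^T,e^{-T})+O(\ell)$. Hence $F$ is partially hyperbolic,
with $E^c,E^u,E^s$ close to
$\langle\partial_s,V^0\rangle,\langle V^u\rangle,\langle V^s\rangle$, and
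$\tilde F$ is $8$-Lipschitz.

Call a curve a \emph{$u$-curve} if it makes an angle at most $\pi/4$ with
$V^u$. Its \emph{width} is the integral of the $V^u$-component of its
velocity, in absolute value. The map $\tilde F$ takes $u$-curves to
$u$-curves and multiplies widths by factors in $[2,8]$.

Let $(s_n,v_n)$ be the $\tilde F$-orbit of a point $x$. Then
$(v_n)_{n\ge0}$ is a chain. Let $\xi^+(x)$ be the point at which it aims.
Since $\tilde D$ commutes with $v\mapsto-v$ and is locally $O(\ell)$-close to
isometries, $(-v_{-n})_{n\ge0}$ is a chain for $\tilde D^{-1}$. This is the
twist defined by $-\chi$. Let $\xi^-(x)$ be the point at which that chain
aims. The maps $\xi^\pm$ have closed graphs, so they are continuous. They are
$\Gamma$-equivariant, and $\xi^\pm\circ\tilde F=\Phi\circ\xi^\pm$.

\begin{Prop}\label{prop:coh}
$F$ is dynamically coherent and plaque expansive. Its center-stable and
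center-unstable leaves are given by the level sets of $\xi^+$ and $\xi^-$.
\end{Prop}

\begin{proof}
The forward endpoint of a vector is constant along $V^0$ and $V^s$, and moves
with nonzero speed along $V^u$. By \eqref{eq:aim}, $\xi^+(s,v)$ is visually
$o(1)$-close to the forward endpoint of $v$. So there are universal constants
$r,c_0>0$ with the following property. If a $u$-curve of width at most $r$
goes from $(s,v)$ to $x'$, then $|u(v,\xi^+(x'))|\le1$, and
\begin{equation}\label{eq:sep}
\pm u(v,\xi^+(x'))\ge c_0\qquad\text{if the width is at least }r/8 .
\end{equation}
The sign is given by the direction of the curve. In the latter case $\xi^+$
separates the ends of the curve. By iterating, it also separates the ends of
all shorter $u$-curves. The same holds for $\xi^-$ in backward time, so
Lemma~\ref{lem:fol} applies.

Take two plaque-respecting $\e$-pseudo-orbits that stay $\e$-close, with $\e$
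and the plaques much smaller than $\ell$. Lift them to close pseudo-orbits
$x_n,x'_n$ of $\tilde F$. Then $\xi^+(x_n)=\Phi^n\xi^+(x_0)$ and
$\xi^+(x'_n)=\Phi^n\xi^+(x'_0)$. The $T^1\HH$-components of $x_n$ form a
chain, which aims at both $\xi^+(x_0)$ and $\xi^+(x'_0)$. By
Lemma~\ref{lem:unique} these points coincide. The same is true for $\xi^-$.
So $x_n$ and $x'_n$ lie in a common plaque.
\end{proof}

\subsection{Crossing times}

Since the short geodesic is nonseparating, there are $a\in\Gamma$ and
half-planes $P^j=a^jP^0$ such that $P^{j+1}\subset P^j$, and their walls
$c^j,c^{j+1}$ bound a common chamber $Q^j$. From now on $\eta$ is the common
point of the ideal boundaries of all $P^j$.

For each $s$ there is $v$ with $\xi^+(s,v)=\eta$. To see this, apply
\eqref{eq:sep} and the intermediate value theorem on the unstable horocycle
of a vector pointing at $\eta$. Fix $x$ with $\xi^+(x)=\eta$, and let $t_j$
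be the first time at which its orbit reaches $P^j$. Then $t_j<\infty$ and
$t_j\to\infty$.

\begin{Lem}\label{lem:cross}
Suppose that $d(v_{n+1},\phi^T\tilde Dv_n)\le\rho$ for all $n\ge0$, where
$T\in[1,2]$ is constant and $0\le\rho\le\ell$. Then every limit point of
$t_{j+1}/t_j$ equals $\kappa(T)+O(\rho)$, where
$$
\kappa(T)=\frac{T+\ell}{T-\ell}.
$$
\end{Lem}

\begin{proof}
In this proof $O(1)$ may depend on $\ell$, but not on $j$ or $n$. Put
$\zeta=\xi^-(x)$. Take $j$ so large that $t_j\ge1$ and $\zeta$ is outside the
ideal boundary of $P^{j-1}$. Write $c=c^j$, with positive side $P^j$. By
\eqref{eq:aim} and its backward version, $z_n$ is $o(1)$-close to the
geodesic from $\zeta_n$ to $\eta_n$.

Let $e_j$ be the first $n$ for which $z_n$ lies in $P^j_n$ at distance more
than $1$ from $c_n$. Then $t_j\le e_j\le t_{j+1}$. A half-plane once reached
remains reached, and $d(z_{n+1},\tau z_n)\le2+o(1)$. Therefore $z_n$ is
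within distance $4$ of $c_n$ for $t_j-1\le n\le e_j$. At the two ends of this
interval, $z_n$ is at distance more than $1$ from $c_n$: first on the side of
$\zeta_n$, and then on the side of $\eta_n$.

Move the picture at time $n$ by the isometry
$(g_{c_{n-1}}\cdots g_{c_0})^{-1}$, and mark the result with a bar. Then
$\bar c_n=c$. The half-plane $P^{j+1}_n$ becomes $A_c^{n\ell}P^{j+1}$. The
complement of $P^{j-1}_n$ becomes the $A_c^{-n\ell}$-image of the complement
of $P^{j-1}$. Let $\pi$ be the orthogonal projection to $c\cong\rr$, with the
origins on the walls $c^j$ chosen $a$-equivariantly. Then
$$
\pi(\bar\eta_n)=n\ell+O(1),\qquad \pi(\bar\zeta_n)=-n\ell+O(1).
$$
A ray that starts at distance at least $1/2$ from $c$ and moves away from $c$
has a projection of bounded length. Consequently
\begin{equation}\label{eq:ends}
\pi(\bar z_{t_j-1})=-\ell t_j+O(1),\qquad \pi(\bar z_{e_j})=\ell e_j+O(1).
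\end{equation}

Since $\chi=0$ near $c$, the vectors $\bar v_n$, $t_j-1\le n\le e_j$, form a
$\rho$-pseudo-orbit of $\phi^T$. Let $\eta^*$ be the forward endpoint of the
last of them. Backward induction gives $u(\bar v_n,\eta^*)=O(\rho)$. So the
Busemann function of $\eta^*$ drops by $T+O(\rho)$ at each step, and each
step has length at most $T+O(\rho)$. Comparing with \eqref{eq:ends}, we get
$$
(T+O(\rho))(e_j-t_j)=\ell(e_j+t_j)+O(1).
$$

At time $e_j$ the point $z_n$ lies in the chamber $\tau^nQ^j$, so all
half-planes strictly containing $P^{j+1}$ are reached. By \eqref{eq:ends},
its distance from $P^{j+1}_n$ is $O(1)$. Hence $t_{j+1}=e_j+O(1)$ by
\eqref{eq:progress}, and the lemma follows.
\end{proof}

\begin{Lem}\label{lem:dist}
Let $\eta^j$ be an endpoint of $c^j$. For large $j$:

a) the $V^u$-orbit of $x$ contains a point $x^j$ with $\xi^+(x^j)=\eta^j$
and $d(x,x^j)\le C\,2^{-t_{j-1}}$;

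b) every $y$ with $\xi^+(y)=\eta^j$ satisfies
$d(x,y)\ge C^{-1}8^{-t_{j+1}}$.
\end{Lem}

\begin{proof}
a) Take $n=t_{j-1}-1$. Then $z_n\notin P^{j-1}_n$, so $P^j_n$ is seen from
$z_n$ under an angle $o(1)$. Its ideal boundary contains $\eta_n$ and
$\eta^j_n$. Hence $u(v_n,\eta^j_n)=o(1)$. The $\tilde F^n$-image of the
$V^u$-orbit of $x$ is a $u$-curve. By \eqref{eq:sep}, it contains a point
with $\xi^+=\eta^j_n$ within width $r$ of $\tilde F^nx$. Pull this point
back.

b) Take $n=t_{j+1}$. The complement of $P^j_n$ is now seen from $z_n$ under
an angle $o(1)$. Its ideal boundary contains $\zeta_n$ and $\eta^j_n$. So
$v_n$ points almost directly away from $\eta^j_n$, whereas the vector of
$\tilde F^ny$ points almost at it. Thus $d(\tilde F^nx,\tilde F^ny)$ is
bounded below, and $\tilde F$ is $8$-Lipschitz.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twist}}

Let $F,F'$ be two maps as above, possibly equal, with boundary maps
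$\xi^+_F,\xi^+_{F'}$. Let $\hh$ be a map defined near $x$ on its $V^u$-orbit,
such that $\xi^+_{F'}\circ\hh=\xi^+_F$. Let $t_j$ and $t'_j$ be the crossing
times of $x$ and $\hh(x)$. By Lemma~\ref{lem:dist},
$$
d(x,x^j)\le C\,2^{-t_{j-1}},\qquad d(\hh(x),\hh(x^j))\ge C^{-1}8^{-t'_{j+1}}.
$$
If
\begin{equation}\label{eq:ratio}
\limsup t'_{j+1}/t'_j<\liminf t_{j+1}/t_j,
\end{equation}
then $t'_{j+1}/t_{j-1}\to0$, and $\hh$ is not \ho at $x$ with any exponent.

a) Let $K$ be a point and $f_T=\phi^TD$. Proposition~\ref{prop:coh} gives
coherence and plaque expansivity. Let $\hh$ be a leaf conjugacy from $f_T$ to
$f_{T'}$, lifted close to the identity. For any $y$, the sequence
$y_n=\hh^{-1}\tilde f_{T'}^n\hh(y)$ is a plaque-respecting pseudo-orbit of
$\tilde f_T$. So $\xi_{f_T}^+(y_n)=\Phi^n\xi_{f_T}^+(y)$. The
$\tilde f_{T'}$-orbit of $\hh(y)$ is close to $(y_n)$, so it aims at
$\xi_{f_T}^+(y)$. Thus $\xi^+_{f_{T'}}\circ\hh=\xi^+_{f_T}$. Since $\kappa$
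is strictly decreasing, Lemma~\ref{lem:cross} with $\rho=0$ gives
\eqref{eq:ratio} for $T'>T$.

b) Let $K$ be a long circle with disjoint open arcs $I_1,I_2$. In
\eqref{eq:F0} choose $T=i$ on $I_i$ and $\psi(\overline{I_i})\subset I_i$.
Let $F$ be $\rho$-close to $F_0$ in $C^1$, with $\rho$ small. Then both sets
$I_i\times T^1S$ are forward invariant. Take $x$ over $I_1$ with
$\xi^+(x)=\eta$. Since $E^c$ is close to $\langle\partial_s,V^0\rangle$, a
path in the center leaf joins $x$ to a point over $I_2$.

Let $\hh$ be the center or center-stable holonomy along this path, starting
from a smooth transversal that contains an arc of the $V^u$-orbit of $x$. It
preserves $\xi^+$. By Lemma~\ref{lem:cross}, the two sides of
\eqref{eq:ratio} are $\kappa(2)+O(\rho)$ and $\kappa(1)+O(\rho)$. So
\eqref{eq:ratio} holds for small $\rho$. \qed

\section{Plaque expansivity lost}\label{sec:pa}

In this section we prove Theorem~\ref{thm:pa}. A Dehn twist delays the
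separation of two leaves. A pseudo-Anosov map can delay it forever.

\subsection{The example}

Let $\varphi$ be a diffeomorphism of a closed oriented surface $S$ in a
pseudo-Anosov class with dilatation $\nu>1$. The space of hyperbolic metrics
on $S$ is connected. So there is a smooth family of hyperbolic metrics $g_s$,
$s\in\rr$, with $g_{s+1}=\varphi^*g_s$. Put
$$
Z=\{(s,v): s\in\rr,\ v\in T^1(S,g_s)\}\big/\ (s+1,v)\sim(s,d\varphi\,v).
$$
This is a closed $4$-manifold fibered over the circle. Let $F$ be the
time-one map of the fiberwise geodesic flow. It preserves $s$, and also the
product of $ds$ with the Liouville measures.

The tangent bundle to the fibers splits as $E^s\oplus\rr V^0\oplus E^u$,
where $V^0$ generates the flow. In $TZ/\rr V^0$ the subbundle
$E^s\oplus E^u$ is invariant and hyperbolic, and $dF$ acts trivially on the
quotient line. The usual geometric series gives a continuous invariant
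complement to this subbundle. Its preimage in $TZ$ is a plane field $E^c$,
transverse to the fibers, on which $dF^{\pm n}$ grows at most linearly. So
$F$ is partially hyperbolic.

We work on the regular cover
$\tilde Z=\{(s,v): v\in T^1(\tilde S,g_s)\}$, where $\tilde S$ is the
universal cover of $S$. The ideal boundaries of all $(\tilde S,g_s)$ are
canonically identified. Let $\xi^\pm(s,v)$ be the endpoints of the
$g_s$-geodesic of $v$. These maps are continuous by the stability of
quasigeodesics. They are invariant under the lifted flow, and their level
sets are permuted by the deck transformations. The unstable and stable leaves
are horocycles in the fibers, on which $\xi^+$ and $\xi^-$ respectively are
injective. By Lemma~\ref{lem:fol}, $F$ is dynamically coherent. Its lifted
center leaves are the sets
$$
L(\zeta,\eta)=\bigcup_{s\in\rr}\{s\}\times(\text{the $g_s$-geodesic from $\zeta$ to $\eta$}).
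$$

Fix $a\in\pi_1(S)$ representing an essential simple closed curve. Let
$\ell_s$ be the $g_s$-length of its geodesic, and $d_s$ the $g_s$-distance in
$\tilde S$. In Subsection~\ref{app:pa} we prove that, for $s\ge t\ge0$,
\begin{equation}\label{eq:pa}
d_s(z,z')\le C\nu^{s-t}\big(d_t(z,z')+1\big),\qquad \ell_s\ge c\,\nu^s .
\end{equation}

\subsection{Two pseudo-orbits that never separate}

Let $\zeta,\eta$ be the repelling and attracting fixed points of $a$. Let
$A_s\subset\tilde S$ be its $g_s$-axis. Fix any small $\e>0$.

Take $x_0\in L(\zeta,\eta)$ with $s=0$, and put $x_n=\tilde F^nx_0$ for
$n\le0$. For $n\ge0$, obtain $x_{n+1}$ from $\tilde Fx_n$ by moving inside the
leaf to the level $s_{n+1}=(n+1)\e$. This can be done along a path of length
$O(\e)$, because $E^c$ is uniformly transverse to the fibers. So $(x_n)$ is a
plaque-respecting $O(\e)$-pseudo-orbit.

The footpoints $z_n\in A_{s_n}$ satisfy $d_{s_n}(z_n,z_{n+1})\le2$. By
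\eqref{eq:pa}, for $n\ge0$,
\begin{equation}\label{eq:slow}
d_{s_n}(z_0,z_n)\le3C\sum_{i<n}\nu^{s_n-i\e}\le C_\e\,\nu^{s_n}.
\end{equation}
In view of the lower bound on $\ell_s$, this says that the pseudo-orbit never
advances by more than a bounded number of periods of $a$.

Fix $\sigma\in\pi_1(S)\setminus\langle a\rangle$, and let $s=s_n$ with
$n\ge0$. The closed geodesic is simple, so $\sigma A_s$ crosses neither $A_s$
nor $a\sigma A_s$. Hence its orthogonal projection to $A_s$ has length at
most $\ell_s$. It contains the point $\sigma z_n$, and by \eqref{eq:pa} and
\eqref{eq:slow},
$$
d_s(z_n,\sigma z_n)\le2d_s(z_n,z_0)+d_s(z_0,\sigma z_0)\le C'_\e\,\nu^s .
$$
So the projection of $\sigma\eta$ to $A_s$ is within
$\ell_s+C'_\e\nu^s$ of $z_n$. Therefore the projection of the point
$\eta'=a^k\sigma\eta\ne\eta$ lies ahead of $z_n$ by at least
$$
(k-1)\ell_s-C'_\e\nu^s\ge\big((k-1)c-C'_\e\big)\nu^s .
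$$
Choose $k$ so that $R=(k-1)c-C'_\e\ge\ln(1/\e)$. Then the projection of
$\eta'$ is at least $R$ ahead of $z_n$ for all $n\ge0$. The same holds for
$n<0$, where $s=0$ and $z_n$ lies behind $z_0$.

Send $\zeta,\eta,z_n$ to $\infty,0,i$ in the upper half-plane. Then
$|\eta'|\le e^{-R}\le\e$. So for every $n\in\zz$ there is a point
$x'_n\in L(\zeta,\eta')$, in the same fiber as $x_n$, with
$d(x_n,x'_n)=O(\e)$. The points $\tilde Fx'_n$ and $x'_{n+1}$ are
$O(\e)$-close and have the same $\xi^\pm$. By Lemma~\ref{lem:fol} they lie in
a common plaque.

Thus $(x_n)$ and $(x'_n)$ project to plaque-respecting
$O(\e)$-pseudo-orbits of $F$ that stay $O(\e)$-close. The constants in these
$O(\e)$ do not depend on $\e$. The two pseudo-orbits do not lie in common
plaques, because $\xi^+(x_n)\ne\xi^+(x'_n)$. Since $\e$ is arbitrary, the
center foliation is not plaque expansive.

\subsection{Incoherent perturbations}

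We use the following theorem from \cite{BFFP}: a partially hyperbolic
diffeomorphism of a closed Seifert $3$-manifold with hyperbolic base, whose
induced action on the base has a pseudo-Anosov component, is not dynamically
coherent.

Let $R_t$ be the flow of a smooth vector field on $Z$ with $ds=1$, and put
$G=R_{1/k}\circ F$. As $k\to\infty$, $G$ tends to $F$ in $C^\infty$, so it is
partially hyperbolic for large $k$. It preserves the form $ds$. Hence its
stable and unstable bundles are tangent to the fibers, and its center bundle
is transverse to them. The iterate $G^k$ preserves the fiber $T^1S$ over
$s=0$ and is partially hyperbolic on it. It induces the pseudo-Anosov class
of $\varphi$ on $S$. If $G$ were coherent, the intersections of its
center-stable and center-unstable foliations with this fiber would make
$G^k|T^1S$ coherent. This contradicts the quoted theorem, and completes the
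proof of Theorem~\ref{thm:pa}. \qed

\section{Appendix}

\subsection{The size of the leaves}\label{app:size}

We prove the bound in \eqref{eq:small}. Here $o(1)$ refers to $\rho\to0$, and
we use the charts and the norm of Section~\ref{sec:gap}.

Let $\Pi_0=\sup_{b,m}|\beta_b(m)|$, so that $\Pi_0=o(1)$. The base
coordinates of a point of $W_b$ and of its image are related by
$y'=dh\,y+o(1)|y|+O(\rho)$. Solve this for the unstable component of $y$ and
read off the stable component of $y'$. We get
$\Pi_0\le(\lambda+o(1))\Pi_0+O(\rho)$, so $\Pi_0=O(\rho)$.

Let $\Pi_1=\sup_{b,m}\|d\beta_b(m)\|$, so that $\Pi_1=o(1)$. Take $N$ from
\eqref{eq:dom}, and let $q<1$ be the maximum of the left side there. The map
$d\G^N$ takes a tangent vector $(v,w)$ of $W_b$ to a tangent vector
$(v',w')$ of $W_{b_N}$, where
$$
|w'|\le(\|df_b^N(m)\|+o(1))|w|,\qquad v'=dh^Nv+o(1)|v|+O(\rho)|w|.
$$
Since $|v'|\le\Pi_1|w'|$, it follows that
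$|v^u|\le\big((q+o(1))\Pi_1+O(\rho)\big)|w|$. Using $\G^{-N}$ we get the same
bound for $|v^s|$. Hence $\Pi_1\le(q+o(1))\Pi_1+O(\rho)$, and
$\Pi_1=O(\rho)$.

\subsection{The boundary map of the twist}\label{app:bdry}

We prove \eqref{eq:bdry}. Apply isometries in the source and the target that
take $v$ and $\tilde Dv$ to a fixed vector at the center of the unit disc.
Then $\tau$ becomes a $(1+O(\ell))$-bi-Lipschitz map of $\HH$. It fixes the
center, and is $O(\ell)$-close to the identity on the ball of radius $20$. By
Mori's theorem \cite{A}, $K$-quasiconformal self-maps of the disc fixing the
center are equicontinuous on the closed disc. Any limit of our maps as
$\ell\to0$ is an isometry fixing a ball pointwise, so it is the identity.
Thus the normalized map $\Phi$ tends to the identity, uniformly in $v$. This
implies \eqref{eq:bdry}.

\subsection{Stretching by a pseudo-Anosov map}\label{app:pa}

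We prove \eqref{eq:pa}; see \cite{FM} for the background. Let $\varphi_0$ be
the pseudo-Anosov homeomorphism isotopic to $\varphi$, and $d_*$ the lift to
$\tilde S$ of its singular flat metric. The lifts of $\varphi_0$ are
$\nu$-Lipschitz for $d_*$, and a lift $\tilde\varphi$ is at bounded distance
from one of them. Therefore
$d_*(\tilde\varphi z,\tilde\varphi z')\le\nu\,d_*(z,z')+C$. Iterating,
$$
d_*(\tilde\varphi^kz,\tilde\varphi^kz')\le C\nu^k\big(d_*(z,z')+1\big).
$$
The metrics $d_s$, $0\le s\le1$, are uniformly quasi-isometric to $d_*$, and
$d_{s+k}(z,z')=d_s(\tilde\varphi^kz,\tilde\varphi^kz')$. This gives the first
inequality.

Every essential simple closed curve has a positive intersection number with
each invariant measured foliation of $\varphi_0$. For one of the two
foliations, $\varphi^k$ multiplies this number by $\nu^k$. The intersection
number bounds the flat length from below. By the same quasi-isometry, flat
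and hyperbolic lengths of closed geodesics are comparable. This gives the
second inequality.

\end{document}
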